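\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\AAA}{\mathbb{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\NE}{\overline{NE}}
\newcommand{\Mzn}{\overline{M}_{0,n}}
\newcommand{\git}{/\!/}
\newcommand{\step}[1]{\medskip\noindent\underline{Step #1:}}

\begin{document}
\title[Infinitely many contractions]{Moduli spaces of pointed stable rational curves have infinitely many contractions}
\author{Claude}
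\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in characteristic zero, for all large $n$, the space $\Mzn$ has infinitely many birational morphisms onto normal projective varieties. One of them contracts an extremal ray and is finite on the boundary: its exceptional locus is a disjoint union of smooth curves meeting $M_{0,n}$. As an application, in every genus there are infinitely many normal projective compactifications of $M_{g,n}$ between the Deligne--Mumford space and a Hassett space.
\end{abstract}
\maketitle

\section{Introduction}

By a \emph{contraction} we mean a birational morphism onto a normal projective variety. Two contractions are identified if they contract the same curves. Many contractions of $\Mzn$ are known \cite{Hassett,Kapranov}. Among them are the log canonical models for $K+\alpha D$, where $D$ is the boundary \cite{AS,FS,Simpson}. Kiem and Moon \cite{KiemMoon} arranged these into a finite tower of blow-ups
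\begin{equation}\label{tower}
\Mzn\to\cdots\to\overline M_{0,n\cdot\epsilon_2}\to\overline M_{0,n\cdot\epsilon_1}\to(\PP^1)^n\git SL(2),
\end{equation}
whose terms are Hassett's spaces of weighted pointed curves.

One would like a list of all contractions. The list would be finite if $\Mzn$ were a Mori dream space \cite{HuKeel}. It would also be finite under the F-conjecture \cite{GKM,KMc}, which says that the one-dimensional boundary strata, or \emph{F-curves}, generate the cone of curves. The first statement fails by work of Castravet and Tevelev \cite{CT2}, now extended to all $n\ge7$ \cite{Braun}. The second has just been disproved by Alexeev \cite{Ale1,Ale2}. Neither result produces a new morphism. The first concerns rational maps, and the second concerns numerical classes, while nef line bundles on moduli spaces of curves need not be semiample in characteristic zero \cite{Keel2}.

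We show that the list is infinite, and that F-curves do not govern it. The ground field is algebraically closed of characteristic zero.

\begin{theorem}\label{thmA}
For every sufficiently large $n$ there is a contraction of $\Mzn$ whose exceptional locus is a nonempty disjoint union of smooth curves, all numerically equivalent and all meeting $M_{0,n}$. In particular $\Mzn$ has a contractible extremal ray which contains no curve lying in the boundary.
\end{theorem}

Keel and McKernan \cite{KMc} proved that an extremal ray is spanned by an F-curve if it has a contraction which lowers the Picard number by one and whose exceptional locus is not a curve. In Theorem \ref{thmA} the exceptional locus is a curve.

\begin{theorem}\label{thmB}
For every sufficiently large $n$, the space $\Mzn$ has infinitely many contractions.
\end{theorem}

Since there are finitely many F-curves, infinitely many of these morphisms contract exactly the same F-curves. The infinitude persists for contractions which leave the interior untouched, and in every genus.

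\begin{theorem}\label{thmC}
There is an integer $n_0$ with the following property. Let $g\ge0$, $n\ge n_0$ and $0<\epsilon\le 1/n_0$, with $2g-2+n\epsilon>0$. Then the reduction morphism $\overline M_{g,n}\to\overline M_{g,n\cdot\epsilon}$ factors through infinitely many contractions of $\overline M_{g,n}$.
\end{theorem}

Thus infinitely many normal projective compactifications of $M_{0,n}$ lie between the two ends of \eqref{tower}. By contrast, Smyth's stable modular compactifications \cite{Smyth} are finite in number.

\medskip

Our only recent input is the statement that the F-conjecture fails (Theorem \ref{alexeev}). It gives an extremal ray $\gamma$ which does not come from the boundary. Along a curve with class near $\gamma$, all marked points are generically distinct. Any four points of $\PP^1$ are permuted by a Klein four-group of M\"obius transformations, so we can glue M\"obius copies of the marked points along quadruples, and distinctness passes from copy to copy. With enough copies, the classical constructions of von Staudt and Hua \cite{Hua} force the marked points to obey the arithmetic of a function field.

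Two difficulties remain. First, $\gamma$ need not contain a curve. We must approximate it by a curve $C$, and the number of copies has to be fixed before the equations of $C$ are known. Proposition \ref{propagate} shows that constant cross-ratios alone carry a bounded amount of information to the whole function field. Second, we have no control of the genus of $C$, so a line bundle of degree zero need not be trivial on $C$ or on its thickenings. We handle $C$ by the Mordell--Weil theorem, and the thickenings by adding marked points until the conormal bundle is very positive.

The idea of marking many points of $\PP^1(k(t))$, and of treating degenerations as colorings constrained by constant cross-ratios, is taken from \cite{Ale1}. Exceptional fibers of products of forgetful maps were used by Castravet and Tevelev \cite{CT1} to construct rigid curves.

\medskip

Section 2 collects the preliminaries, and Section 3 contains three rigidity results for maps between projective lines. Theorems \ref{thmA}, \ref{thmB} and \ref{thmC} are proved in Sections 4, 5 and 6.

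\section{Preliminaries}

The theorems are preserved by extension of the ground field, so we work over $k=\overline\QQ$.

\subsection{Cross-ratios}\label{cross}
For a finite set $T$ write $M_T=\overline M_{0,T}$. A quadruple $Q\subset T$ defines the cross-ratio morphism $h_Q:M_T\to\PP^1$ and the class $H_Q=h_Q^*\cO(1)$. The boundary divisors $\Delta_A$ generate $\mathrm{Pic}(M_T)$ \cite{Keel1}, and each of them is a component of a fiber of some $h_Q$.

A surjection $T\to T'$ gives an embedding $M_{T'}\to M_T$, by attaching fixed tails. It is a section of a forgetful morphism. Hence a smooth projective curve $B$ and a map $\iota:T\to\PP^1(k(B))$ with at least four values define a morphism $B\to M_{\iota(T)}\to M_T$. We call this a \emph{simple curve}. An irreducible curve meeting the interior is simple. Since boundary strata are products, a curve in the boundary is numerically a sum of simple curves with non-injective $\iota$.

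Throughout, $k'\subset K'$ denote fields of characteristic zero, with $k'$ algebraically closed in $K'$. The main example is $k\subset k(B)$. A \emph{circle} in $\PP^1(K')$ is a M\"obius image of $\PP^1(k')$. Given a map $\iota$ from a set to $\PP^1(K')$, we call $\iota(x)$ the \emph{color} of $x$. A quadruple is \emph{active} if its colors do not lie on a circle, that is, if they are distinct and their cross-ratio is not in $k'$. For a simple curve, $Q$ is active exactly when $H_Q\cdot B>0$.

The source of $\iota$ will usually lie in $\PP^1(K)$ for another field $K$. There we define circles using the algebraic closure of $\QQ$ in $K$, and \emph{rational circles} using $\QQ$. The basic condition, called the quartet rule in \cite{Ale1}, is
\begin{itemize}
\item[(H)] no four points on a circle are active.
\end{itemize}
Let $\Sigma\subset\PP^1(\QQ(t))$ contain $\infty,0,1,t$. We say that $\iota$ is \emph{standard} on $\Sigma$ if, after a M\"obius transformation of the target, $\iota(f)=f(\tau)$ for all $f\in\Sigma$ and some $\tau\in K'\setminus k'$.

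All these conditions are first-order in $(K',k')$ and the values of $\iota$. So if infinitely many of them imply a statement about finitely many values, for all $(K',k')$, then finitely many already do. We refer to this as \emph{compactness}.

\subsection{Interior rays}
\begin{theorem}[{\cite[Corollary 1.2]{Ale1}}]\label{alexeev}
In characteristic zero, the F-curves do not generate $\NE(\Mzn)$ for $n$ sufficiently large.
\end{theorem}

\begin{definition}
An \emph{interior ray} is an extremal ray of $\NE(M_G)$ which is not in the closed cone generated by the curves in the boundary. We identify it with a generator $\gamma$. A quadruple $Q$ is \emph{essential} if $H_Q\cdot\gamma>0$. A \emph{$\gamma$-curve} is an irreducible curve which meets the interior and on which $h_Q$ is nonconstant exactly for the essential $Q$.
\end{definition}

For the least $n$ at which the F-conjecture fails, every curve in the boundary is an effective combination of F-curves. So there is an interior ray with $|G|\ge5$. Also, by \S\ref{cross} and induction, every extremal ray of $\NE(M_T)$ is the image of an interior ray of $M_{T'}$, for some surjection $T\to T'$.

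\begin{lemma}\label{ray}
Let $\gamma$ be an interior ray of $M_G$.
\begin{enumerate}
\item $\gamma$ is a limit of rays of $\gamma$-curves.
\item Suppose $|G|\ge5$. For distinct $a,b,c,d\in G$ there is $e\in G$ such that $\{a,b,c,e\}$ and $\{a,b,d,e\}$ are essential.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $\phi$ be the product of the inessential $h_Q$. A $\phi$-ample divisor becomes ample after adding a pull-back, so it is positive on $\gamma$. By Kleiman's criterion $\gamma$ lies in the closed cone of curves contracted by $\phi$. Being extremal, it is a limit of rays of irreducible contracted curves. Those close to $\gamma$ are $\gamma$-curves.

(2) Suppose not. Put $a=\infty$ and $b=0$. On any $\gamma$-curve the remaining points then take the form $c_1,\dots,c_r,\tau d_1,\dots,\tau d_s$, with constants $c_i,d_j$ and a parameter $\tau$. The intersection numbers of this curve with the boundary do not depend on the constants. So by (1) such a curve spans the ray $\gamma$. We may assume $r\ge2$. As $c_2$ tends to $c_1$, the limit cycle acquires a component in the boundary. Its class lies on the ray $\gamma$ by extremality, a contradiction.
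\end{proof}

\subsection{Klein involutions}\label{klein}
Let $\gamma$ be an interior ray with $|G|\ge5$, and let $x=(x_i)_{i\in G}$ be distinct points of a projective line over some field. For each essential $Q$ there are three M\"obius involutions which permute the points $x_Q$ in two pairs. Let $\cK(x)$ be the group generated by all these \emph{Klein involutions}. If $\sigma$ belongs to $Q$ and $w\in\cK(x)$, then the tuples $wx$ and $w\sigma x$ have the same set of four points in the positions $Q$.

\begin{lemma}\label{words}
Let $a,b,c,d\in G$ be distinct. Then $\cK(x)$ contains the transformation fixing $x_a,x_b$ and sending $x_c$ to $x_d$, and the parabolic transformation fixing $x_a$ and sending $x_b$ to $x_c$. They are given by words which do not depend on $x$.
\end{lemma}

\begin{proof}
Put $(x_a,x_b,x_c,x_d)=(\infty,0,1,u)$ and take $e$ as in Lemma \ref{ray}. The involutions $x_e/z$ and $ux_e/z$ compose to $f_1(z)=uz$. In the same way $f_2(z)=(1-u)z+u$ lies in $\cK(x)$. Finally $(f_1f_2)^{-1}f_2f_1(z)=z+1$.
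\end{proof}

\subsection{Harmonic quadruples}\label{harm}
A quadruple is \emph{harmonic} if its cross-ratio is $-1$. The quadruples
\begin{equation}\label{staudt}
(\infty,y;\,y-x,y+x),\qquad(1,-1;\,x,1/x),\qquad(x,-x;\,1,x^2)
\end{equation}
are harmonic. Hence, starting from a set containing $\infty,0,1$ and repeatedly completing triples to harmonic quadruples, one obtains the field which the set generates.

Let $(p_1,p_2;p_3,p_4)$ be harmonic and let $q_1$ be a point off its circle. Move a fifth point of its rational circle to $\infty$. In the affine $\QQ$-plane spanned by $p_1,p_2,q_1$, choose a general point $q_2$ on the line $p_1q_1$, and put $q_3=p_3q_1\cap p_2q_2$ and $q_4=p_2q_1\cap p_1q_3$. Then $p_4$ lies on $q_2q_4$. We call these nine points a \emph{quadrangle} for the quadruple. Conversely, in an affine plane over any field of characteristic zero, eight points with the same collinear and non-collinear triples have $(p_1,p_2;p_3,p_4)$ harmonic. This also holds over a local ring, with non-collinearity read in the residue field. To see it, take $q_1,\dots,q_4$ as a projective frame.

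\section{Maps between projective lines}

\subsection{Translations}
\begin{proposition}\label{transl}
Let $\iota:\PP^1(k(t))\to\PP^1(K')$ satisfy \textup{(H)} and
\begin{itemize}
\item[(P)] if $(a,b,c,d)$ is active, so is its image under the parabolic transformation fixing $a$ and sending $b$ to $c$.
\end{itemize}
If $(\infty,0,1,t)$ is active, then $\iota$ is standard on $\PP^1(\QQ(t))$.
\end{proposition}

\begin{proof}
The main claim is that \emph{if $(a,b,c,d)$ is active, then $\iota$ is injective on the rational circle through $a,b,c$.} Normalize the quadruple to $(\infty,0,1,u)$, with $\iota(\infty)=\infty$. Call a triangle active if it is active together with $\infty$. By (P), an active triangle stays active when translated by any of its edge vectors.

Let $O=\{x\in k:\iota(x)\ne\infty\}$ and let $\langle O\rangle$ be the additive group it generates. By (H), $\iota(O)$ lies on an affine $k'$-line $\ell_0$. The triangle $(u,u+1,2u)$ is active, so the finite colors of $u+k$ lie on a line $\ell_1$. Say that $z$ is \emph{off} a line if $\iota(z)$ is finite and not on it.

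Let $x,y\in O$ have different colors. Such differences $x-y$ generate $\langle O\rangle$. If $z$ is off $\ell_0$, then (P) applied to $(x,y,z)$ shows that $z+x-y$ is off $\ell_0$ and differs in color from $z$. So for $h\in\langle O\rangle$ the points $u+h+x$ and $u+h+y$ have distinct finite colors. The same argument with $u+x,u+y$ shows that all of $2u+\langle O\rangle$ is off $\ell_1$. Thus $(u+h+x,\,u+h+y,\,2u+h+x)$ is active. Translating by $-u$, we find that $h+x$ and $h+y$ have distinct finite colors. Therefore $O$ is a group, and its translations permute the color classes of $\PP^1(k)$. The same holds with $0$ and $\infty$ interchanged, so $SL_2(\ZZ)$ permutes these classes. In particular
\begin{equation}\label{inv}
\iota(x)=\iota(0)\iff 1/x\notin O\qquad(x\in k^*).
\end{equation}

Let $\vartheta=1+1/\vartheta$ be the golden ratio and $A=\ZZ[\vartheta]$. By \eqref{inv} one of $\vartheta,1/\vartheta$ is in $O$, so $A\subset O$. By \eqref{inv} again, points of $A$ which differ by a unit have different colors. This applies to each side of each active triangle. So we may slide a side along its line by an element of $A$, scale it by a unit, and translate by edges. It follows that
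\[
(cu+h,\ cu+h+1,\ c'u+h')\ \text{ is active for }c,c',h,h'\in A,\ c-c'\in A^*.
\]
The numbers $c=0,1,\vartheta,\vartheta^2$ differ pairwise by units. Hence the four sets $\iota(cu+A)$ span four lines $\ell_c$, and each set avoids the other three lines.

Take distinct $c,d\in\{1,\vartheta,\vartheta^2\}$ and the unit $e=(c-d)/c$. For $h\in A$, the line through $h$ and $du$ meets the line through $h+1$ and $du+e$ at $cu+(1-c/d)h$. By (H), the lines $\ell_0,\ell_c,\ell_d$ are coplanar. Projecting $\ell_0$ to $\ell_c$ from $\iota(du)$, and back from $\iota(du+e)$, gives a projectivity of $\ell_0$ which sends $\iota(h)$ to $\iota(h+1)$. So this projectivity does not depend on $c,d$. Its fixed points are $\ell_0\cap\ell_c$ and $\ell_0\cap\ell_d$, taken in the projective plane. Comparing the three choices of $\{c,d\}$, we see that it has a single fixed point. It is therefore parabolic, and has infinite order because the characteristic is zero. So $\iota$ is injective on $\ZZ$. By \eqref{inv} we get $\QQ\subset O$, and then $\iota$ is injective on $\QQ$. This proves the claim.

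By \S\ref{harm} it remains to show the following. If $(p_1,p_2;p_3,p_4)$ is harmonic and $\iota$ is standard on $\{\infty,0,1,t,p_1,p_2,p_3\}$, then the colors of the $p_i$ are harmonic. Choose $q_1\in\{\infty,0,1,t\}$ off the circle of the $p_i$, so that $(p_1,p_2,p_3,q_1)$ is active, and form a quadrangle. By the claim, a point of an active quadruple may be moved along a rational circle through it and two of the others. So the triangle $(p_1,p_2,q_1)$ in the plane of the quadrangle is active, and then so are all non-collinear triples in that plane. Collinear triples stay collinear by (H). Now apply \S\ref{harm}.
\end{proof}

\subsection{Rings}\label{rings}
Let $\Sigma\subset\PP^1(\QQ(t))$ be a finite set containing $\infty$, $t$, and all integers of absolute value at most $N$, where $N\ge2$. Let $\gamma$ be an interior ray of $M_G$ with $G\supset\Sigma$. Let $\xi$ be the $G$-tuple with $\xi_f=f$ for $f\in\Sigma$, whose other entries are indeterminates. Let $\cU$ be the multiplicative group generated by the differences of its finite entries, and $R$ the ring generated by $\cU$. Then $\cK=\cK(\xi)$ lies in $PGL_2(R)$.

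\begin{lemma}\label{ring}
Let $\iota:\PP^1(R)\to\PP^1(K')$ fix $\infty,0,1$. Suppose that for each $w\in\cK$ the map $\iota\circ w$ is standard on $\Sigma$, and that no quadruple $w(\infty,r-v,r,r+v)$ with $r,v\in R$ is active. Then $\iota|_R$ is a ring homomorphism, and $\iota(\mu r)=\mu\,\iota(r)$ for $r\in R$ and $\mu\in PGL_2(\ZZ[1/N!])$.
\end{lemma}

\begin{proof}
By Lemma \ref{words}, $\cK$ contains $z+1$, and affine maps with every multiplier in $\cU$. So it contains all $uz+r$ with $u\in\cU$, $r\in R$. It also contains $t/z$, hence $1/z$. Consequently $\iota$ is finite on $R$, and $\iota(r+iu)$ is an affine function of $i\in\ZZ$.

Fix $r\in R$. For $u,v\in\cU$ we can write
\[
\iota(r+iu+jv)=\iota(r)+i\beta_u+j\beta_v+ij\,\delta(u,v),\qquad\beta_u,\beta_v\neq0.
\]
The colors for $(i,j)=(-1,-1),(0,0),(1,1)$ are collinear over $k'$, and so are those on the other diagonal. This forces $\delta(u,v)=0$ unless $\beta_u,\beta_v$ are proportional over $k'$. Suppose they are. Since $\beta_{vt}$ is not proportional to $\beta_v$, we have $\beta_{v-vt}=\beta_v-\beta_{vt}$, and hence $\delta(u,vt)=\delta(u,v-vt)=0$. The function $\iota(r+iu+jv+lvt)$ is affine in each variable. Setting $l=-j$ gives $\delta(u,v-vt)=\delta(u,v)-\delta(u,vt)$. So $\delta(u,v)=0$ in all cases, and $\iota$ is additive on $R$.

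The map $1/\iota(1/z)$ satisfies the same hypotheses, so it is additive too. Call $y$ \emph{exceptional} if $y,1-y\in\cU$. Such elements generate $\cU$. For $u\in\cU$, the identity
\[
\frac1{uy}+\frac1{u-uy}=\frac1{uy-uy^2}
\]
now gives $\iota(u)\iota(uy^2)=\iota(uy)^2$. So $\iota(uy^i)$ is a geometric progression. If $z$ is also exceptional, then $\iota(uy^i)=\iota(uzy^i)+\iota(u(1-z)y^i)$, so these three progressions have the same ratio. Thus $\iota(uy)/\iota(u)$ does not depend on $u$, and $\iota$ is multiplicative.

The group $PGL_2(\ZZ[1/N!])$ is generated by affine maps and $1/z$. For such a generator $\mu$, the map $\mu^{-1}\iota\mu$ satisfies the hypotheses and agrees with $\iota$ on $\cU$, hence on $R$. The last assertion follows by induction on word length.
\end{proof}

\subsection{Propagation}
Let $K$ have transcendence degree one over $\QQ$. Let $\iota:\PP^1(K)\to\PP^1(K')$ satisfy (H) and fix $\infty,0,1$, and write $x'=\iota(x)$. Fix a subset $S\subset\PP^1(K)$ and a $k'$-subspace $V\subset K'$ of dimension $s$, with $0<s<\infty$. Put $d=8s+1$. Nonzero elements $z_i\in K'$ are \emph{independent} if the sum $\sum Vz_i$ is direct. On a first reading one may take $S=\PP^1(K)$ and $V=k'$; the general case is needed for Corollary \ref{list}.

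Let $I\subset K^*$ be finite, with $\iota(I)\subset K'^*$. A \emph{vector on $I$} is a formal sum $p=\sum_{x\in I}a_xx$ with $a_x\in\ZZ^2$. Let $|p|$ be the largest absolute value of its coordinates. Put
\[
\bar p=\sum a_xx\in K^2,\qquad p'=\sum a_xx'\in K'^2,\qquad[p,q]=\det(p',q').
\]
We identify nonzero pairs with points of projective lines. The vector $p$ is \emph{good} if $p'=0$, or if $\bar p$ is a point of $S$ with color $p'$. The set $I$ is \emph{good} if all vectors on it are good.

Call $q$ a \emph{direction} at $p$ if $[p,q]\ne0$ and the span of $p,q$ contains three pairwise non-proportional good vectors. These have distinct colors, so they give three distinct points of $S$. Hence $\bar p$ is a point of the rational circle through them. By (H), its color lies on the circle
\[
Z_q=\{\lambda p'+\mu q':(\lambda:\mu)\in\PP^1(k')\}.
\]
We say that $p$, or the point $\bar p$, is \emph{pinned by $S$} if there are finitely many directions $q$ such that $\bigcap Z_q=\{p'\}$ and two of the elements $[p,q]$ are independent. We call $S$ \emph{closed} if it contains every point that it pins. In that case pinned vectors are good.

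A \emph{clique} is a set $\Omega\subset K^*$ containing $1$, with $\iota(\Omega)\subset K'^*$, such that every vector $p$ on a pair of its elements with $|p|\le2d^2$ is good.

\begin{proposition}\label{propagate}
Suppose that $S$ is closed. Suppose that some clique generates the field $K$ and contains a set $J$ of $(s+1)(2s+1)$ elements such that each of the families $(x')_{x\in J}$ and $(1/x')_{x\in J}$ is independent. Then $\iota$ is a field embedding and $S=\PP^1(K)$.
\end{proposition}

\begin{proof}
Let $\Omega$ be any clique containing a set $J$ of this kind. In (a)--(c), all sets are finite subsets of $\Omega$.

(a) \emph{Suppose that $I$ has two elements with independent colors. Let $F$ be a nonzero form over $k'$ of degree at most $6s$ in the coordinates of a vector. If all $p$ with $|p|\le d^2$ and $F(p)\ne0$ are good, then $I$ is good.}

We use induction on $|p|$, assuming $p'\ne0$. Consider the grid of vectors $q$ whose coordinates have absolute value in $\{1,\dots,d\}$ and sign opposite to those of $p$, where $0$ counts as positive. For $1\le j\le d$ we have $|p+jq|\le\max(|p|-1,d^2)$. If $F(q)\neq0$, then $F(p+jq)\ne0$ for at least three of these $j$. So $q$ is a direction whenever $F(q)\ne0$ and $[p,q]\ne0$.

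A point $r\ne p'$ lies on $Z_q$ only if $\det(q',r)\in k'\det(p',r)$. This is a nontrivial linear condition on $q$, by the assumption on $I$. For the same reason $[p,q_1]$ and $[p,q_2]$ are independent outside the zeros of a nonzero polynomial of degree $s$ in each $q_i$. A nonzero polynomial of degree less than $d$ in each variable cannot vanish on the grid. So $p$ is pinned.

Taking $F=1$, we see that a pair with independent colors is good.

(b) \emph{Suppose that $I\cup\{x\}$ and $I\cup\{y\}$ are good, and that $x'y',e'x',f'y'$ are independent for some $e,f\in I$. Then $I\cup\{x,y\}$ is good.}

Write $p=v+ax+by$, with $v$ a vector on $I$. For $v=(e,f)$, $a=(0,1)$, $b=(1,0)$ the three elements $[v,ax]$, $[v,by]$, $[ax,by]$ are independent. So they are independent whenever $F(p)\ne0$, for a suitable nonzero minor $F$ of degree $6s$. Let $F(p)\neq0$ and $|p|\le d^2$. Then two linearly independent $k'$-combinations of $v,ax,by$ never have bracket zero. Put $q_1=ax+2by$ and $q_2=2ax+by$. The vectors $q_i$, $p-q_i$, $2p-q_i$ are good, so $q_1,q_2$ are directions. Their circles meet only at $p'$, and $[p,q_1],[p,q_2]$ are independent. So $p$ is pinned, and (a) applies.

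(c) \emph{Every finite subset of $\Omega$ is good.}

A set whose inverse colors are independent is good, by induction from pairs, using (b) with $e=f$. Next, a subspace of dimension $m$ meets at most $m$ summands of a direct sum nontrivially. So the independence hypothesis in (b) holds for all $x,y$ once $I$ contains $2s+1$ elements of $J$. Split $J$ into $s+1$ parts of that size. For any $x\notin J$ there is a part $J_0$ such that the inverse colors of $J_0\cup\{x\}$ are independent. So $J_0\cup\{x\}$ is good, as is $J$. By (b) and induction, $J\cup\{x\}$ is good, and then every finite set containing $J$ is good.

(d) Now let $\Omega$ be a maximal clique containing the given one, and let $\Lambda$ be its $\QQ$-span. By (c), $\iota$ is $\QQ$-linear on $\Lambda$, and maximality gives $\Omega=\{x\in\Lambda:x'\ne0\}$. Since $a/x+b/y=(ay+bx)/xy$, inversion takes cliques to cliques, and it inverts their colors. So the same conclusions hold for the maximal clique $\Omega^{-1}$.

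If $x\in\Lambda$ and $x'\ne0,1$, we get $1/x+1/(1-x)\in\Omega^{-1}$. Hence $x-x^2$ lies in $\Omega$ and has color $x'-x'^2$. Shifting by rational constants, we see that $\Lambda$ is closed under squares and that $\iota$ preserves them. So $\Lambda$ is a ring and $\iota|_\Lambda$ is a homomorphism. Its image is not algebraic over $\QQ$, so it is injective. Every point of $\PP^1(K)$ is a ratio of elements of $\Lambda$, and (c) finishes the proof.
\end{proof}

\begin{corollary}\label{list}
Let $C$ be a smooth projective curve of genus $g$ over $k$, and let $K\subset k(C)$ be a finitely generated field with $Kk=k(C)$. Let $\iota$ be the inclusion and let $V=H^0(C,\cO(Z))$, where $Z$ is an effective divisor of degree $3g$. There is a finite set $S_0\subset\PP^1(K)$ with the following property. For any finite $T_0\supset S_0$, the other points of $\PP^1(K)$ can be listed as $z_1,z_2,\dots$ so that $z_i$ is pinned by $T_0\cup\{z_1,\dots,z_{i-1}\}$. Moreover the ratio of two independent elements has degree greater than $2g$.
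\end{corollary}

\begin{proof}
The powers of a function in $K$ with a pole of order greater than $3g$ are independent. Take $1$, enough of these powers, and generators of $K$. They form a clique as soon as $S$ contains a certain finite set $S_0$. By Proposition \ref{propagate}, the smallest closed set containing $S_0$ is $\PP^1(K)$. Each pinning uses finitely many points, so the list exists. If $\deg u\le2g$, then Riemann--Roch gives $f\ne0$ with $f,uf\in V$. This proves the last assertion.
\end{proof}

\section{Construction of an exceptional curve}

In this section we prove a more precise form of Theorem \ref{thmA}.

\begin{theorem}\label{main}
Let $\Sigma\subset\PP^1(\QQ(t))$ be finite. There is a smooth projective curve $\Gamma$ over $\QQ$, with function field $K\supset\QQ(t)$, such that for every large $n$ there is a set $\Sigma\subset T\subset\PP^1(K)$ of $n$ points with these properties.
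\begin{enumerate}
\item The induced morphism $\Gamma\to M_T$ is a closed embedding.
\item There is a contraction of $M_T$ which maps each component of $\Gamma_k$ to a point and is an isomorphism elsewhere.
\end{enumerate}
\end{theorem}

The components of $\Gamma_k$ are Galois conjugate. They are numerically equivalent, because the boundary divisors are defined over $\QQ$. So Theorem \ref{thmA} follows.

Enlarge $\Sigma$ to contain $\infty,t,t^2,\dots,t^5$ and all integers of absolute value at most $N=2\cdot162^2$. The proof has five steps.

\step{1} \emph{There is an interior ray $\gamma$ of some $M_G$, with $G\supset\Sigma$, such that every $\gamma$-curve is standard on $\Sigma$.}

\medskip
By Proposition \ref{transl} and compactness, there is a finite set $\Sigma\subset\Sigma_1\subset\PP^1(k(t))$ with the following property. A map on $\Sigma_1$ is standard on $\Sigma$ if $(\infty,0,1,t)$ is active and (H), (P) hold for quadruples within $\Sigma_1$.

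Start from any interior ray $\gamma_0$ of $M_{G_0}$ with $|G_0|\ge5$, an essential quadruple $Q_0$, and $\gamma_0$-curves $C_i$ whose rays tend to $\gamma_0$. Let $Q$ be an ordered quadruple in $\Sigma_1$ with nonconstant cross-ratio. Since $h_{Q_0}$ is nonconstant on $C_i$, some point of $C_i$ over $\overline{k(t)}$ is represented by a tuple $x$ of distinct points with $x_{Q_0}=Q$. By Lemma \ref{words} there is a chain of M\"obius copies $x=x^0,x^1,\dots,x^r$ such that consecutive copies share an essential quadruple and $x^r_{Q_0}$ is the translate of $Q$ appearing in (P). The length and the positions of the shared quadruples do not depend on $i$.

Adjoin the points of all these chains to $\Sigma_1$. After passing to a subsequence, the coincidences among them do not depend on $i$. We obtain a fixed set $Y\supset\Sigma_1$ and curves $B_i\to M_Y$ meeting the interior. Put $\sigma_i=[B_i]/\deg_{B_i}t$. The image of $\sigma_i$ under the forgetful map to each copy of $M_{G_0}$ tends to a positive multiple of $\gamma_0$. Every cross-ratio of $Y$ is a fixed rational function of $t$ and of the cross-ratios of the tuples $x$. So all $H_Q\cdot\sigma_i$ are bounded, and hence so are the intersection numbers of $\sigma_i$ with the boundary divisors. Let $\sigma$ be a limit point.

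Write $\sigma$ as a sum of extremal classes, and choose a summand $\sigma'$ on which $H_{(\infty,0,1,t)}$ is positive. If $Q\subset\Sigma_1$ lies on a circle, then $H_Q\cdot\sigma'=0$. Since $\gamma_0$ is extremal, $\sigma'$ maps to a multiple of $\gamma_0$ in each copy. These multiples are equal along a chain, since consecutive copies share an essential quadruple. So if $H_Q\cdot\sigma'>0$, the same holds for the translate of $Q$.

Now $\sigma'$ is the image of an interior ray $\gamma$ of $M_G$, for a surjection $Y\to G$. For any $\gamma$-curve $C$, the map $\Sigma_1\to G\to\PP^1(k(C))$ satisfies (H) and (P), and $(\infty,0,1,t)$ is active. So it is standard on $\Sigma$. In particular $\Sigma\to G$ is injective.

\step{2} \emph{The choice of $\Gamma$.}

\medskip
Use the notation of \S\ref{rings} for this $\gamma$. Let $x$ be the tuple given by a $\gamma$-curve $C$, normalized so that $x_f=f$ for $f\in\Sigma$. Let $K\subset k(C)$ be the field generated by its entries over $\QQ$. Then $\xi\mapsto x$ defines a homomorphism $R\to K$. We claim that there is a finite set $W$ of words in the Klein involutions, closed under prefixes and \emph{independent of $C$}, such that
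\begin{itemize}
\item[$(*)$] if $\iota:\PP^1(K)\to\PP^1(K')$ satisfies (H), fixes $\infty,0,1$, and $\iota\circ w$ is standard on $\Sigma$ for all $w\in W$, then $\iota$ is a field embedding.
\end{itemize}

Indeed, let $\xi_i,\xi_j$ be entries other than $0,\infty$. Lemma \ref{ring} gives
\[
\iota(\mu(\xi_i/\xi_j))=\mu(\iota\xi_i/\iota\xi_j),\quad
\iota(a\xi_i+b\xi_j)=a\,\iota\xi_i+b\,\iota\xi_j,\quad\iota(a/b)=a/b,
\]
and $\iota\xi_i\neq0,\infty$. Here $a,b$ and the entries of the nonsingular matrix $\mu$ are integers of absolute value at most $162$. These are finitely many statements on $\PP^1(R)$. By compactness they need standardness only for $w$ in a finite set $W$. Apply this to the composite $\PP^1(R)\to\PP^1(K)\to\PP^1(K')$, for which the other hypothesis of Lemma \ref{ring} follows from (H). We find that the entries $x_i\ne0,\infty$ form a clique for $V=k'$ and $S=\PP^1(K)$, where $2d^2=162$. Proposition \ref{propagate} with $J=\{1,t,\dots,t^5\}$ gives $(*)$.

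Choose an open cone $U\ni\gamma$ in $N_1(M_G)$ which contains no class of a curve in the boundary, and on which all essential $H_Q$ are positive. Consider tuples $(\beta_w)\in\NE(M_G)^W$ satisfying $H_Q\cdot\beta_w=H_Q\cdot\beta_{w\sigma}$ whenever $w\sigma\in W$ and $\sigma$ is a Klein involution of $Q$. Call such a tuple \emph{bad} if some $\beta_w$ is not in $U$.

The bad tuples form a closed set, stable under scaling, inside a pointed cone. So their convex hull is a closed pointed cone. It does not contain $(\gamma,\dots,\gamma)$. Indeed, by extremality and the matching conditions, every summand of this tuple is a multiple of it. Hence there is a divisor class $E$ on $M_G^W$ which is nonnegative on bad tuples and negative on $(\gamma,\dots,\gamma)$.

By Lemma \ref{ray} we can now fix a $\gamma$-curve $C$ such that $E$ is negative on $([C],\dots,[C])$. Let $x$ and $K$ be as above, and let $\Gamma$ be the smooth projective curve over $\QQ$ with function field $K$. Replace $C$ by its normalization. It is a component of $\Gamma_k$; let $g$ be its genus. The tuples $wx$ define a morphism $\Gamma\to M_G^W$, and $-E|_\Gamma$ is ample.

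By the Mordell--Weil theorem, the Picard group of the $\QQ$-curve $\Gamma$ is finitely generated. Every ample class has a multiple of the form $v^*\cO(1)$ with $v\in K$. So we can choose $v_1,\dots,v_r\in K$ such that
\begin{equation}\label{MW}
-E|_\Gamma\ \text{ is interior to the cone spanned by the }v_j^*\cO(1)\text{ in }\mathrm{Pic}(\Gamma)_\QQ.
\end{equation}

\step{3} \emph{The choice of $T$.}

\medskip
Choose a finite set $T_0\subset\PP^1(K)$ containing the tuples $wx$ for $w\in W$, the functions $v_j$, the set $S_0$ of Corollary \ref{list}, and functions which embed $\Gamma$ in a product of lines. Then $\Gamma$ embeds in $M_{T'}$ for every finite $T'\supset T_0$. Let $N^*_{T'}$ be the conormal bundle of $C$ in $M_{T'}$. We can also arrange that
\begin{equation}\label{gen}
\text{the }dh_Q\text{, for harmonic }Q\subset T_0\text{, generate }N^*_{T_0}\text{ at the generic point.}
\end{equation}

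To see this, build $T_0$ from the entries of $x$ by harmonic completions. A tangent vector to $M_{T_0}$ at the generic point of $\Gamma$ is a function $\delta:T_0\setminus\{\infty\}\to K$ with $\delta0=\delta1=0$. If it is killed by these $dh_Q$, it is determined by its values on $x$. The space of possible values decreases as $T_0$ grows, so it stabilizes. Once it has, each such $\delta$ extends to $K$ in such a way that $z\mapsto z+\varepsilon\,\delta z$, with $\varepsilon^2=0$, preserves harmonic quadruples. By \eqref{staudt}, $\delta$ is a derivation, so it is tangent to $\Gamma$. This gives \eqref{gen}.

Next choose a finite set $T_1\supset T_0$ with two properties.
\begin{enumerate}
\item[(i)] Every map on $T_1$ satisfying the hypotheses of $(*)$ agrees on $T_0$ with a field embedding of $K$. This is possible by compactness, since the ideal of relations among the finite elements of $T_0$ is finitely generated.
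\item[(ii)] For each harmonic quadruple in $T_0$, the set $T_1$ contains a quadrangle such that $q_1$ has degree greater than $2g$ in the affine coordinate of its plane with $p_1=0$, $p_2=1$.
\end{enumerate}
Finally let $T=T_0\cup\{z_1,\dots,z_m\}$ be as in Corollary \ref{list}, where $m$ is any integer large enough that $T\supset T_1$. Thus $|T|$ takes all large values.

Let $\phi$ be the product of the morphisms $h_Q$ on $M_T$, over all $Q\subset T$ lying on a circle. It contracts the components of $\Gamma_k$. Pull $E$ back to $M_T$ by the forgetful maps given by the tuples $wx$. We claim that
\begin{equation}\label{nonneg}
E\cdot B\ge0\ \text{ for every irreducible curve }B\not\subset\Gamma_k\text{ contracted by }\phi.
\end{equation}

By \S\ref{cross} it suffices to show that a simple curve $(B,\iota)$ contracted by $\phi$, with $E\cdot B<0$, has injective $\iota$ and lies in $\Gamma_k$. The map $\iota$ satisfies (H), and we normalize it to fix $\infty,0,1$. The classes of the images of $B$ in the copies of $M_G$ satisfy the matching conditions, by \S\ref{klein}. They do not form a bad tuple, so all lie in $U$. Inessential quadruples of $wx$ lie on circles, so each image is a $\gamma$-curve. By Step 1, $\iota\circ w$ is standard on $\Sigma$ for all $w\in W$. By (i), $\iota$ agrees on $T_0$ with an embedding $\theta:K\to k(B)$.

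This embedding extends to $k(C)$, mapping $k$ onto $k$ and circles onto circles. Each $z_i$ is the only common point of some circles through triples of earlier points. So (H) and induction give $\iota(z_i)=\theta(z_i)$. Thus $\iota=\theta$ on $T$, which proves \eqref{nonneg}.

\step{4} \emph{Every quotient bundle of $N_T^*$ has slope greater than $2g$.}

\medskip
Otherwise $N_T^*$ has a nonzero semistable quotient bundle $\cE$ of slope at most $2g$. A nonzero section of $\cE$ has at most $2g$ zeros. Therefore
\begin{equation}\label{zero}
\alpha,\beta\in H^0(\cE),\quad\alpha+u\beta=0,\quad\deg u>2g\quad\Longrightarrow\quad\alpha=\beta=0.
\end{equation}
The quotient $\cE$ defines a first-order thickening $C'\subset M_T$ of $C$. Its ring of global functions is the local ring $A=k\oplus H^0(\cE)$. The cross-ratio of any quadruple on a circle restricts to an element of $A$.

Let $Q\subset T_0$ be harmonic. Consider its quadrangle from (ii) over the generic point of $C'$, in the affine coordinate with $p_1=0$, $p_2=1$ and $q_1=u$. Each further point divides a segment between two earlier ones in a ratio lying in $A$. So each point has the form $\alpha+\beta u$ with $\alpha,\beta\in A$. By \eqref{zero}, the elements $1$ and $u$ are linearly independent over $A$. Hence all collinearities of the quadrangle hold in the plane $A^2$. By \S\ref{harm}, $h_Q=-1$ in $A$, which means that $dh_Q$ maps to zero in $\cE$. By \eqref{gen}, the map $N^*_{T_0}\to\cE$ is zero.

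Suppose that $N^*_{T'}\to\cE$ is zero for $T'=T_0\cup\{z_1,\dots,z_{i-1}\}$. Write $z_i=\bar p$, and take directions $q_1,q_2$ with $[p,q_1],[p,q_2]$ independent. Let $h_j$ be the cross-ratio of $z_i$ with three points of $T'$ on the circle parametrized by $\bar p+\lambda\bar q_j$. As a function of the point $z_i$, it is a M\"obius function of $\lambda$ with constant coefficients. So the ratio $u$ of $\partial h_1/\partial z_i$ to $\partial h_2/\partial z_i$ along $C$ is a constant multiple of $[p,q_2]/[p,q_1]$. It has degree greater than $2g$, by Corollary \ref{list}.

The form $dh_1-u\,dh_2$ is a rational section of $N^*_{T'}$, so it maps to zero in $\cE$. By \eqref{zero}, so does $dh_1$. But $dh_1$ and $N^*_{T'}$ generate $N^*_{T'\cup\{z_i\}}$ at the generic point. By induction $N_T^*\to\cE$ is zero, a contradiction.

\step{5} \emph{The contraction.}

\medskip
In characteristic zero, Step 4 implies that $N_T^*$ is ample and that all quotients of $\mathrm{Sym}^jN^*_T$ have slope greater than $2gj$ \cite[\S6.4]{Laz}. So $H^1(C,\mathrm{Sym}^jN_T^*)=0$ for $j\ge1$. The same holds on the conjugates of $C$. Consequently a line bundle on $M_T$ which is trivial on $\Gamma$ is trivial on every infinitesimal neighborhood of $\Gamma$.

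Let $H$ be an ample divisor on $M_T$. By \eqref{MW}, for large $a$ there are rational numbers $c_j\ge0$ such that
\[
D_0=H+aE+\sum_jc_jH_{(\infty,0,1,v_j)}
\]
restricts to zero in $\mathrm{Pic}(\Gamma)_\QQ$. Let $\widetilde M$ be the blow-up of $M_T$ along $\Gamma$, with exceptional divisor $\mathsf E$. Choose a rational $\delta>0$ with $H-\delta\mathsf E$ ample.

The divisor $D_0-\delta\mathsf E$ is ample on $\mathsf E$, because the conormal bundle is ample. On an irreducible curve not in $\mathsf E$ and contracted by $\phi$, its degree is at least that of $H-\delta\mathsf E$, by \eqref{nonneg}. By Kleiman's criterion it is ample over the target of $\phi$. Adding to $D_0$ the pull-back of a sufficiently ample divisor under $\phi$, we get $D$ such that $D-\delta\mathsf E$ is ample and $D|_\Gamma$ is torsion.

Let $\cI$ be the ideal of $\Gamma$ and let $l$ be large and divisible. The sections of $\cO(lD)\otimes\cI^{l\delta}$ embed $M_T\setminus\Gamma$. This sheaf has no $H^1$, by Serre vanishing on $\widetilde M$. So a trivializing section of $\cO(lD)$ on the subscheme defined by $\cI^{l\delta}$ lifts to $M_T$. Hence $|lD|$ is base point free and contracts exactly the components of $\Gamma_k$. Its Stein factorization is the contraction required in Theorem \ref{main}. \qed

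\begin{remark}
The proof gives no useful bound on $n$ and does not determine $g$. If $g>0$, the Picard number may drop by more than one, although the contracted curves span a single ray.
\end{remark}

\section{Infinitely many contractions}

We prove Theorem \ref{thmB} by contracting curves in the universal curve over $\Gamma$.

Choose a pencil of plane cubics with nine distinct rational base points $P_0,\dots,P_8$ and with all members irreducible. The pencil through eight general rational points will do. The blow-up $Y$ of the base points has $-K_Y$ nef. It contains infinitely many $(-1)$-curves, namely the sections of its elliptic fibration. Let $E_i$ be the exceptional curves, and let $F$ be the class of a fiber of the projection $Y\to\PP^1$ from $P_0$.

In suitable coordinates, the lines not through $P_0$ are the graphs of the functions $a+bt$, and $E_0$ is the section $\infty$. Let $\Sigma$ consist of $\infty$ and finitely many such functions over $\QQ$. We include $0,1,t$ and the lines $P_iP_j$ for $1\le i<j\le8$. We also arrange that each function after $0,1,t$ is a rational affine combination of two earlier ones. For $i\ge1$ let $\Sigma_i\subset\Sigma$ be the set of lines through $P_i$. \emph{Any two of the sets $\Sigma_i$ meet.}

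The set $\Sigma$ defines an embedding $\PP^1\subset M_\Sigma$. The affine combinations give constant cross-ratios whose differentials generate its conormal bundle generically. So this bundle is a sum of line bundles of nonnegative degree. Let $S$ be the preimage of $\PP^1$ in the universal curve $M_{\Sigma\cup\{*\}}$. It is the blow-up of $\PP^2$ at $P_0$ and at all intersection points of the lines in $\Sigma$. In particular there is a birational morphism $b:S\to Y$.

\begin{lemma}\label{extend}
Let $D$ be a big and base point free divisor on $Y$. There is a line bundle $L$ on $M_{\Sigma\cup\{*\}}$ which is nef on the fibers over $M_\Sigma$ and restricts to $b^*D$ on $S$. Every section of $L|_S$ extends to the formal neighborhood of $S$.
\end{lemma}

\begin{proof}
Write $D=aF+eE_0-\sum_{i\ge1}m_iE_i$. Intersecting with $E_i$ and $F-E_i$ gives $0\le m_i\le e$. For $A\subsetneq\Sigma\setminus\{\infty\}$, let $m(A)$ be the largest $m_i$ with $\Sigma_i\subset A$, or zero if there is none. Put
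\[
L=aH_{(\infty,0,1,t)}+e\,\Delta_{\{\infty,*\}}-\sum_Am(A)\,\Delta_{A\cup\{*\}}.
\]
The set of lines through a point contains $\Sigma_i$ only if that point is $P_i$. So $L|_S=b^*D$.

Root a fiber at the marking $\infty$. Take a component, let $A$ be the set of markings on or below it, and let $A_1,\dots,A_r$ be the sets of markings on its downward branches. The degree of $L$ on the component is $m(A)-\sum m(A_j)$, with $e$ in place of $m(A)$ for the root. Since the $\Sigma_i$ meet pairwise, at most one $m(A_j)$ is nonzero. So the degree is nonnegative.

The symmetric powers of the conormal bundle of $S$ are sums of line bundles $b^*\cO(jF)$ with $j\ge0$. The divisor $D+jF-K_Y$ is nef and big. So $H^1(S,b^*(D+jF))=H^1(Y,D+jF)=0$ by Kawamata--Viehweg vanishing, and sections extend.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Apply Theorem \ref{main} to $\Sigma$, obtaining a contraction $M_T\to X$. Let $f$ be the composite $M_{T\cup\{*\}}\to M_T\to X$. For each $(-1)$-curve $R\subset Y$, choose a big and base point free divisor $D_R$ which has degree zero on $R$ and on no other curve. Let $L_R$ be the pull-back to $M_{T\cup\{*\}}$ of the line bundle given by Lemma \ref{extend}.

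Then $L_R$ is $f$-generated. Away from the image of $\Gamma$, this holds because $f$ is a family of nodal curves of genus zero, on which $L_R$ is nef. A fiber over the image of $\Gamma$ maps into $S$. There the assertion follows from Lemma \ref{extend} and the theorem on formal functions.

So for a sufficiently ample $H$ on $X$, the bundle $L_R\otimes f^*H$ is globally generated, and it contracts exactly the curves in fibers of $f$ on which $L_R$ has degree zero. The general fiber of $f$ has degree $D_R\cdot F>0$. We thus obtain a contraction $c_R$ of $M_{T\cup\{*\}}$.

The universal curve over a component of $\Gamma_k$ lies in a fiber of $f$ and maps onto $Y$. For each $(-1)$-curve $R'$, choose an irreducible curve in it which maps onto $R'$. This curve is contracted by $c_R$ if and only if $R=R'$. So the $c_R$ are pairwise distinct.
\end{proof}

\section{Compactifications of $M_{g,n}$}

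We finish by moving these contractions into rational tails.

\begin{proof}[Proof of Theorem \ref{thmC}]
Choose $n_0$ such that $M_{I\cup\{\infty\}}$ has infinitely many contractions, where $I=\{1,\dots,n_0\}$. Let $L$ be a globally generated line bundle defining one of them.

Let $\AAA^1[I]\to\AAA^I$ be the Fulton--MacPherson space \cite{FM}. It is the blow-up of the product of the ideals of all diagonals \cite{Li}. Its Picard group is generated by the boundary divisors $D_A$, for $A\subset I$ with $|A|\ge2$. The ideal of the diagonal indexed by $A$ pulls back to that of $\sum_{A'\supset A}D_{A'}$. Marking $\infty$ gives a morphism $\AAA^1[I]\to M_{I\cup\{\infty\}}$, which is an isomorphism on each fiber over the small diagonal. Write the pull-back of $L$ as $\sum c_AD_A$, and put $c_A=0$ for $|A|\le1$.

Let $\rho:\overline{\mathcal M}_{g,n}\to\overline{\mathcal M}_{g,n\cdot\epsilon}$ be the reduction morphism of stacks \cite{Hassett}. Let $\Delta_{0,B}$ be the divisor of curves with a rational tail marked by $B$, and put
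\[
D=\sum_{2\le|B|\le1/\epsilon}c_{B\cap I}\,\Delta_{0,B}.
\]

The markings of a weighted stable curve are smooth points. \'Etale locally on $\overline{\mathcal M}_{g,n\cdot\epsilon}$, choose a fiber coordinate near each group of coinciding markings, with different values at different groups. The markings in $I$ then give a map to $\AAA^I$. On the preimage under $\rho$, the ideal of the diagonal indexed by $A$ becomes that of $\sum_{B\supset A}\Delta_{0,B}$, where again $|B|\le1/\epsilon$. So the map lifts to $\AAA^1[I]$, and $D_A$ pulls back to $\sum_{B\cap I=A}\Delta_{0,B}$. Thus $\cO(D)$ is locally the pull-back of $L$, and it is $\rho$-generated.

Taking norms under the finite automorphism groups, we see that a multiple of $D$ is relatively generated on the coarse spaces. It defines a contraction of $\overline M_{g,n}$ through which the reduction morphism factors.

Now fix a curve carrying the markings outside $I$, and attach a varying tail marked by $I$. This gives a copy of $M_{I\cup\{\infty\}}$ in a fiber of $\rho$, on which $D$ restricts to $L$. A curve in this copy is contracted exactly when $L$ has degree zero on it. So different contractions of $M_{I\cup\{\infty\}}$ give different contractions of $\overline M_{g,n}$.
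\end{proof}

\begin{thebibliography}{99}
\bibitem{Ale1} V. Alexeev, \emph{The F-conjecture is false}, arXiv:2612.44920.
\bibitem{Ale2} V. Alexeev, \emph{Counterexamples to the F-conjecture in positive characteristic}, arXiv:2612.44928.
\bibitem{AS} V. Alexeev and D. Swinarski, \emph{Nef divisors on $\Mzn$ from GIT}, in Geometry and Arithmetic, Eur. Math. Soc., 2012.
\bibitem{Braun} L. Braun, \emph{The moduli space of stable rational curves with seven marked points is not a Mori Dream Space}, arXiv:2611.41144.
\bibitem{CT1} A.-M. Castravet and J. Tevelev, \emph{Rigid curves on $\Mzn$ and arithmetic breaks}, Contemp. Math. 564 (2012).
\bibitem{CT2} A.-M. Castravet and J. Tevelev, \emph{$\Mzn$ is not a Mori dream space}, Duke Math. J. 164 (2015).
\bibitem{FS} M. Fedorchuk and D. Smyth, \emph{Ample divisors on moduli spaces of pointed rational curves}, J. Algebraic Geom. 20 (2011).
\bibitem{FM} W. Fulton and R. MacPherson, \emph{A compactification of configuration spaces}, Ann. of Math. 139 (1994).
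\bibitem{GKM} A. Gibney, S. Keel and I. Morrison, \emph{Towards the ample cone of $\overline M_{g,n}$}, J. Amer. Math. Soc. 15 (2002).
\bibitem{Hassett} B. Hassett, \emph{Moduli spaces of weighted pointed stable curves}, Adv. Math. 173 (2003).
\bibitem{HuKeel} Y. Hu and S. Keel, \emph{Mori dream spaces and GIT}, Michigan Math. J. 48 (2000).
\bibitem{Hua} L.-K. Hua, \emph{On the automorphisms of a sfield}, Proc. Nat. Acad. Sci. USA 35 (1949).
\bibitem{Kapranov} M. Kapranov, \emph{Chow quotients of Grassmannians I}, Adv. Soviet Math. 16 (1993).
\bibitem{Keel1} S. Keel, \emph{Intersection theory of moduli space of stable $n$-pointed curves of genus zero}, Trans. Amer. Math. Soc. 330 (1992).
\bibitem{Keel2} S. Keel, \emph{Basepoint freeness for nef and big line bundles in positive characteristic}, Ann. of Math. 149 (1999).
\bibitem{KMc} S. Keel and J. McKernan, \emph{Contractible extremal rays on $\Mzn$}, arXiv:alg-geom/9607009.
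\bibitem{KiemMoon} Y.-H. Kiem and H.-B. Moon, \emph{Moduli spaces of weighted pointed stable rational curves via GIT}, Osaka J. Math. 48 (2011).
\bibitem{Laz} R. Lazarsfeld, \emph{Positivity in Algebraic Geometry II}, Springer, 2004.
\bibitem{Li} L. Li, \emph{Wonderful compactification of an arrangement of subvarieties}, Michigan Math. J. 58 (2009).
\bibitem{Simpson} M. Simpson, \emph{On log canonical models of the moduli space of stable pointed genus zero curves}, Ph.D. thesis, Rice University, 2008.
\bibitem{Smyth} D. Smyth, \emph{Towards a classification of modular compactifications of $M_{g,n}$}, Invent. Math. 192 (2013).
\end{thebibliography}

\end{document}
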